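# Asymptotic Chow stability in every characteristic, and quasi-projective moduli of smooth minimal varieties over ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth canonically polarized varieties and smooth polarized varieties with numerically trivial canonical class are asymptotically Chow and Hilbert stable, in every dimension and every characteristic. The same holds for smooth varieties with nef canonical class, for polarizations close to the canonical class, and for higher-dimensional stable maps with smooth domain. The bounds are uniform in families over ℤ. Consequently, all bounded moduli problems of such objects have quasi-projective coarse moduli schemes over ℤ. This extends Viehweg's quasi-projectivity theorem to positive and mixed characteristic. Over ℂ it gives an algebraic proof of stability results previously obtained from canonical Kähler metrics.

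## 1. Introduction

Mumford's method for constructing a moduli space is to embed varieties by a high power of a polarization, prove that their Chow or Hilbert points are stable, and take the quotient [GIT, Mu]. Seshadri [Se] showed that the last step works over ℤ. The difficult step is stability.

### Previous results

* For curves, stability is due to Mumford and Gieseker [Mu, G2]. Baldwin and Swinarski [BS] extended the construction to stable maps from curves over ℂ. Baldwin [Ba] carried it out over $\mathbb Z[1/d!]$ for maps of degree $d$.
* Gieseker [G1] treated surfaces of general type, and Kempf [Ke] treated abelian varieties. Recently Z. Li [Li], extending work of Morrison, gave an algebraic proof for complex K3 surfaces, allowing ADE singularities.
* Over ℂ, canonically polarized and Calabi–Yau manifolds of any dimension are asymptotically Chow stable. This follows from theorems of Aubin and Yau [Au, Ya], Donaldson [Do] and Zhang [Zh]. For nef canonical class, the metrics needed for Donaldson's theorem are constructed in [JSS, SD]. Odaka [Od] proved K-stability algebraically in the first two cases, but this does not produce a stable embedding.
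* Viehweg [Vi] proved quasi-projectivity of the moduli of polarized manifolds with semiample canonical bundle in characteristic zero.
* In characteristic $p$ there are projectivity results for *proper* moduli spaces [K1, P1, P2]. However, flat families of stable threefolds do not give proper moduli spaces in any positive characteristic [K2].

### New results

We write line bundles additively and denote the canonical class by $K$. A **family** consists of:

* a scheme $S$ of finite type over ℤ;
* a smooth projective morphism $\mathcal X\to S$ with geometrically connected fibres of dimension $n\ge1$;
* a relatively ample line bundle $L$;
* a morphism $\varphi:\mathcal X\to\mathbb P^r$.

Put $B=\varphi^*\mathcal O(1)$. The case of varieties without a map is $r=0$, $B=0$.

For $k\gg0$, each geometric fibre $X$ embeds in $\mathbb P(H^0(X,kL))\times\mathbb P^r$. We form its Chow and Hilbert points using the Segre embedding. As in [BS, Ba], the group $\mathrm{SL}(H^0(X,kL))$ acts through the first factor. Stability always includes finiteness of the stabilizer.

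**Theorem A.** *Fix a family.*

*(a) Suppose that $K+2B\equiv\lambda L$ on every geometric fibre, for some $\lambda\ge0$. Then there is $k_0$ such that, for each $k\ge k_0$, the Chow point of every geometric fibre*
$$X\subset\mathbb P(H^0(X,kL))\times\mathbb P^r$$
*is stable. So is its $m$-th Hilbert point for $m\ge m_0(k)$, where $m_0(k)$ is independent of the fibre.*

*(b) For an arbitrary family there is $j_0$ with the following property. For each $j\ge j_0$, the conclusion of (a), with $L$ replaced by $L+j(K+2B)$, holds for all geometric fibres on which $K+2B$ is nef.*

The theorem applies to a single variety over any algebraically closed field, by spreading out. For (a), recall that numerical triviality of a divisor $D$ is detected by $D\cdot L^{n-1}$ and, if $n\geq 2$, by $D^2\cdot L^{n-2}$.

Let $\mathcal P_{n,r}$ be the moduli stack of triples $(X,L,\varphi)$, where $X$ is smooth, projective and geometrically connected of dimension $n$, the polarization $L$ is an ample section of the Picard scheme, and $\varphi:X\to\mathbb P^r$ is a morphism.

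**Theorem B.** *Work over ℤ or over a field. Let $\mathcal M\subset\mathcal P_{n,r}$ be a locally closed substack of finite type such that $K+2B$ is nef at every geometric point. Then $\mathcal M$ has a coarse moduli scheme that is quasi-projective over the base.*

This covers bounded moduli problems of:

* smooth canonically polarized varieties;
* smooth polarized varieties with nef canonical class, including Calabi–Yau varieties;
* maps $\varphi$ from smooth varieties to a fixed projective scheme such that $K+\varphi^*\mathcal O(c)$ is ample for a fixed $c$.

In the last case, compose with a Veronese embedding and take $L=K+2B$. Inseparable maps and non-reduced automorphism schemes are allowed, and no prime is inverted.

To my knowledge, both theorems are new in positive and mixed characteristic in dimension at least three, apart from special classes such as abelian varieties and certain complete intersections. I also know of no earlier algebraic proof of Theorem A over ℂ in these dimensions. We treat only smooth varieties. We do not address whether fixing the Hilbert polynomial implies boundedness in characteristic $p$.

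### The method

A one-parameter subgroup defines a filtration by ideals $\mathfrak a_t$, and its Chow weight is computed from products of many of these ideals. We compare these products with the Frobenius powers $\mathfrak a_t^{[q]}$.

Sections of Frobenius powers are sections of twists of the vector bundle $F_*\mathcal O_X$, whose slope tends to $K/2$. This is how the canonical class enters (§4). The products are larger than the Frobenius powers, and a subbundle of $F_*\mathcal O_X$ of half the rank bounds the difference from below (§5). This gain absorbs all error terms.

The inclusion $\mathfrak a^{[q]}\subset\mathfrak a^q$ underlies the familiar Hilbert–Kunz proof of Lech's inequality. The idea of exploiting the gap between the two appears, for local rings, in Hanes [Ha].

## 2. A numerical criterion

Fix a family, and put
$$N=h^0(X,kL),\qquad A=kL+B,\qquad V=\frac{A^n}{n!},\qquad \Theta=B+\frac K2,\qquad \mu=\frac{\Theta\cdot L^{n-1}}{L^n}.$$

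**Convention.** Constants $C$, implied constants, and the meaning of "$k$ large" depend only on the family and on explicitly fixed parameters. They do not depend on the fibre, its characteristic, $k$, or any ideal or weighted basis. We always take $k$ large. Pullbacks to birational models are omitted from the notation.

By Riemann–Roch,
$$V/N=1+n\mu/k+O(k^{-2}).\tag{1}$$

### Weights

Let $X$ be a geometric fibre, over an algebraically closed field $\Bbbk$. A *weighted basis* is a basis $s_1,\dots,s_N$ of $H^0(kL)$ with integer weights $0=\rho_1\le\dots\le\rho_N$, where $\rho_N>0$. Let $\bar\rho$ be the average weight. Let $\tau_0,\dots,\tau_r\in H^0(B)$ define $\varphi$.

For real $t\ge0$, let $W_{m,t}\subset H^0(mA)$ be spanned by the products
$$s_{i_1}\cdots s_{i_m}\tau_{j_1}\cdots\tau_{j_m}\qquad\text{with}\quad \rho_{i_1}+\dots+\rho_{i_m}\le t.$$
Let $\mathfrak a_{m,t}\subset\mathcal O_X$ be its base ideal, and put $\mathfrak a_t=\mathfrak a_{1,t}$. Then $\mathfrak a_t$ is generated by the $s_i$ with $\rho_i\le t$, and
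$$\mathfrak a_{m,t}\,\mathfrak a_{m',t'}\subset\mathfrak a_{m+m',t+t'}.$$

Uniform Castelnuovo–Mumford regularity on the Hilbert scheme gives an integer $m_1$, depending only on the family and on $k$, with the following properties. For $m\ge m_1$ the products span $H^0(mA)$, and
$$w(m)=\int_0^\infty\operatorname{codim}W_{m,t}\,dt$$
is a polynomial in $m$ of degree at most $n+1$. Indeed, $w(m)$ is the total weight on the sections of $\mathcal O(m)$ on the flat limit of $X$. Let $w_\infty$ be the coefficient of $m^{n+1}$.

The Hilbert–Mumford criterion takes the following form ([Mu, 2.9 and 2.11]; see also [Mo]).

* The $m$-th Hilbert point is stable if and only if $w(m)<m\,h^0(mA)\,\bar\rho$ for every weighted basis.
* The Chow point is stable if and only if $w_\infty<V\bar\rho$ for every weighted basis.

### The criterion

A *test class for $L$* is a nef ℚ-Cartier class $P$ on an integral projective birational model $X'\to X$ such that $L-P$ is a nonnegative rational multiple of an effective Cartier divisor. For nef classes $G_1,\dots,G_{n-i}$, replacing the factors $P$ by $L$ one at a time gives
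$$0\le P^i\cdot G_1\cdots G_{n-i}\le L^i\cdot G_1\cdots G_{n-i}.\tag{2}$$
Define
$$\sigma_L(P)=\frac{n\,(\Theta\cdot P^{n-1}-\mu P^n)}{L^n}.$$

**Theorem C.** *Let $\kappa>0$, $\eta,\Lambda\ge0$ and $0<\delta\le1$ satisfy*
$$\kappa\,(\Lambda\delta^{1/n}+\eta/\delta)\le 1/256.\tag{3}$$
*Assume that on every geometric fibre:*

*(i) $\operatorname{ord}_x(s)\le\kappa i$ for all $i\geq1$, all nonzero $s\in H^0(iL)$ and all closed points $x$;*

*(ii) $\sigma_L(P)\ge-\min\{\eta,\ \Lambda(1-P^n/L^n)\}$ for every test class $P$.*

*Then, for $k$ large, every weighted basis on every geometric fibre satisfies*
$$w_\infty\le\Bigl(1-\frac1{128\,\kappa k}\Bigr)V\bar\rho.\tag{4}$$

Inequality (4) gives Chow stability. It also gives Hilbert stability uniformly, as follows. We have $0\le w(m)\le mN\bar\rho\,h^0(mA)$. Interpolating at $m_1,\dots,m_1+n+1$ bounds every coefficient of $w$ by $C(k)\bar\rho$. Hence $w(m)\le w_\infty m^{n+1}+C(k)\bar\rho\,m^n$, and (4) implies the Hilbert criterion for $m\ge m_0(k)$.

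It suffices to prove (4) in positive characteristic. A weighted basis in characteristic zero spreads out over a finitely generated subring of $\Bbbk$ whose spectrum maps to $S$. After localizing, it is a basis in each fibre, and the finitely many spaces $W_{m,t}$ with $m_1\le m\le m_1+n+1$ have constant dimension. A closed fibre then has the same polynomial $w$.

**In §§3–6, $X$ is a geometric fibre of characteristic $p>0$.** We write $q$ for a power of $p$, $F$ for the $q$-th power Frobenius, and $\mathcal E=F_*\mathcal O_X$. Since $X$ is smooth, $\mathcal E$ is locally free of rank $q^n$. Limits in $q$ are taken with all other data fixed.

## 3. Three lemmas

Fix $H=\ell L$ such that, on every fibre, $H$ is twice a very ample bundle and both $H+K$ and $H-K-B$ are globally generated. For $1\le j\le n+1$ put
$$D_j=B+K+jH.$$
Both $D_j$ and $(n+2)H-D_j$ are globally generated.

**Lemma 3.1.** *Let $Z$ be an integral projective variety of dimension $d$, with a morphism to $X$ that is birational onto its image. If $M$ is a nef line bundle on $Z$, then*
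$$h^0(Z,M)\le (M+dH)^d/d!.$$

*Proof.* Choose $u_0,\dots,u_d\in H^0(X,H)$ such that the $u_i/u_0$, for $i\geq1$, form a separating transcendence basis of $\Bbbk(Z)$. The $q^d$ monomials
$$u_0^{qd-|\alpha|}u_1^{\alpha_1}\cdots u_d^{\alpha_d},\qquad 0\le\alpha_i<q,$$
are linearly independent over $\Bbbk(Z)^q$. Their products with the $q$-th powers of a basis of $H^0(M)$ are therefore linearly independent over $\Bbbk$. Thus $q^dh^0(M)\le h^0(q(M+dH))$. Let $q\to\infty$ and apply asymptotic Riemann–Roch for nef bundles. ∎

For an ideal $\mathfrak a$ and a line bundle $D$, put
$$c(D,\mathfrak a)=h^0(D)-h^0(\mathfrak a(D)).$$

**Lemma 3.2.** *If $G$ is globally generated, then $c(D,\mathfrak a)\le c(D+G,\mathfrak a)$. For each fixed integer $a\ge0$,*
$$c(kL+aH,\mathfrak a)\le(1+C/k)\,c(kL-aH,\mathfrak a).$$

*Proof.* For the first claim, multiply by a section of $G$ that vanishes at no associated point of $\mathcal O_X/\mathfrak a$.

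The second claim is a weak form of Macaulay's growth bound. Choose $k_1$ such that $jL$ is $0$-regular with respect to $H$ on all fibres whenever $j\ge k_1$. For $k_1\le j<k_1+\ell$, the module
$$Q=\bigoplus_{i\ge0}H^0(jL+iH)\big/H^0(\mathfrak a(jL+iH))$$
is generated in degree zero over a polynomial ring in $d=h^0(H)$ variables. The number $d$ is bounded in the family.

Passing to an initial submodule, $Q$ has a monomial basis that is closed under division. Count the pairs consisting of a basis monomial of degree $i+1$ and a variable dividing it, weighted by the exponent of that variable. Each monomial of degree $i+1$ contributes $i+1$. The pairs with a given quotient of degree $i$ contribute at most $i+d$. Hence
$$(i+1)\dim Q_{i+1}\le(i+d)\dim Q_i.$$
Apply this $2a$ times, with $j\equiv k \pmod \ell$ and $i=k/\ell+O(1)$. ∎

Duality for $F$ gives $\mathcal E^\vee=F_*\mathcal O((1-q)K)$. Also $c_1(F_*\mathcal O(D))=c_1(\mathcal E)+q^{n-1}D$ for every divisor $D$. Together these give
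$$c_1(\mathcal E)/q^n\equiv(1-1/q)\,K/2.\tag{5}$$
Moreover, for $q\gg0$,
$$\mathcal E^\vee(K+(n+1)H)=F_*\mathcal O(K+q(n+1)H)\quad\text{is globally generated},\tag{6}$$
because it is $0$-regular by Serre vanishing.

The next lemma compares $\mathcal E$ with a sum of line bundles, with an error supported on a divisor that does not depend on $q$. This is what makes our estimates independent of $p$. The conductor computation in the proof is classical, and is familiar from Hochster and Huneke's construction of test elements.

**Lemma 3.3.** *Let $\mathfrak a\neq0$ be an ideal. There is a divisor $R\in|K+(n+1)H|$ containing no associated point of $\mathcal O_X/\mathfrak a$, and reduced if $n\ge2$, with the following property. For every $q$ there is a direct sum $\mathcal E'$ of $q^n$ line bundles of the form $\mathcal O(K+jH)$, $1\le j\le n+1$, such that*
$$\mathcal E'(-R)\subset\mathcal E\subset\mathcal E',\qquad \mathcal E\cap\mathfrak a\mathcal E'=\mathfrak a\mathcal E.$$

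*Proof.* General sections $u_0,\dots,u_n$ of $H$ define a finite morphism $\pi:X\to\mathbb P^n$. Its ramification divisor $R$ is locally defined by
$$J=\det(u_i,\partial_1u_i,\dots,\partial_nu_i)_{0\le i\le n}.$$
For a general choice, $J$ is nonzero at any prescribed finite set of points.

Suppose $n\ge2$, and fix a closed point $x$ with local coordinates $y_1,\dots,y_n$. The bundle $H$ separates $2$-jets. In the space of tuples of $2$-jets, $J(x)=0$ is an irreducible hypersurface. It is not contained in the locus $dJ(x)=0$, since the tuple $(1,y_1,\dots,y_{n-1},y_1y_n)$ has $J=y_1$. A dimension count shows that, for general sections, the locus $J=dJ=0$ has codimension at least two in $X$. So $R$ is reduced.

It follows that $d\pi$ has corank one at a general closed point of each component of $R$. For $n=1$ this is automatic.

The bundle $F_*\mathcal O_{\mathbb P^n}$ is a sum of bundles $\mathcal O(-i)$ with $0\le i\le n$. Put $\mathcal E_0=\pi^*F_*\mathcal O_{\mathbb P^n}$. The natural map $\mathcal E_0\to\mathcal E$ is an isomorphism where $\pi$ is étale, so it is injective.

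We claim that $\mathcal E(-R)\subset\mathcal E_0$. Both sheaves are locally free, so it suffices to check this at a general closed point $x$ of each component of $R$. Let $O\subset O'$ be the completed local rings at $\pi(x)$ and $x$. Since the corank is one, $O'=O[z]$ for some $z$. If $g$ is the minimal polynomial of $z$, then $g'(z)$ is an equation of $R$.

The completed stalk of $\mathcal E$ is $O'$, on which this equation acts as multiplication by $g'(z)^q$. The image of $\mathcal E_0$ is $O[z^q]$. By separability, $z^q$ generates the same field extension as $z$. Its minimal polynomial $g_1$ is obtained by raising the coefficients of $g$ to the $q$-th power, so $g_1'(z^q)=g'(z)^q$. The trace dual of $O[z^q]$ is $g_1'(z^q)^{-1}O[z^q]$, and it contains $O'$. This proves the claim.

Put $\mathcal E'=\mathcal E_0(R)$. The kernel of $\mathcal E/\mathfrak a\mathcal E\to\mathcal E'/\mathfrak a\mathcal E'$ is supported on $R$. It vanishes because $R$ contains no associated point of $\mathcal E/\mathfrak a\mathcal E$. ∎

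## 4. Sections of Frobenius powers

In this section $\mathfrak a\ne0$ is an ideal such that $\mathfrak a(kL)$ is globally generated. On its blow-up write $\mathfrak a\mathcal O=\mathcal O(-E)$, and put $M=kL-E$. Then $M/k$ is a test class. Define
$$h(\mathfrak a)=h^0(\mathfrak a(kL)),\qquad f(\mathfrak a)=\liminf_{q\to\infty}\frac{h^0(\mathfrak a^{[q]}(qA))}{q^n}.$$
The projection formula gives $h^0(\mathfrak a^{[q]}(qA))=h^0(\mathfrak a\mathcal E(A))$. By Lemma 3.1 and (2),
$$h(\mathfrak a)\le M^n/n!+Ck^{n-1}.\tag{7}$$

We need two lower bounds for $f$. The first has an error proportional to the number of conditions imposed by $\mathfrak a$.

**Proposition 4.1.** *There is a constant $C_0>0$ such that*
$$\frac{f(\mathfrak a)}V-\frac{h(\mathfrak a)}N\ge-\frac{C_0}k\Bigl(1-\frac{h(\mathfrak a)}N\Bigr).$$

*Proof.* By Lemma 3.3, the space $H^0(\mathcal E(A))/H^0(\mathfrak a\mathcal E(A))$ injects into $H^0(\mathcal E'(A))/H^0(\mathfrak a\mathcal E'(A))$. The summands of $\mathcal E'(A)$ are among the bundles $kL+D_j$. By Lemma 3.2,
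$$V-f(\mathfrak a)\le\max_jc(kL+D_j,\mathfrak a)\le(1+C/k)(N-h(\mathfrak a)).$$
Divide by $V$ and use (1). ∎

The second bound identifies the term of order $k^{n-1}$ when (7) is close to an equality.

**Proposition 4.2.** *Fix $\varepsilon,C_1>0$. If $M^n\ge\varepsilon k^n$ and $h(\mathfrak a)\ge M^n/n!-C_1k^{n-1}$, then*
$$f(\mathfrak a)\ge h(\mathfrak a)+\frac{\Theta\cdot M^{n-1}}{(n-1)!}-Ck^{n-3/2}.$$

*Proof.* **Step 1: line bundles.** Let $D$ be one of the $D_j$, and put $\psi(i)=h^0(\mathfrak a(kL+iD))$. We show that
$$\psi(1)\ge\psi(0)+\frac{D\cdot M^{n-1}}{(n-1)!}-Ck^{n-3/2}.\tag{8}$$

Choose nonzero sections $u,u'$ of $D$ whose divisors have no common component, with $u$ a nonzerodivisor on $\mathcal O_X/\mathfrak a$. Their Koszul complex gives an exact sequence
$$0\to\mathfrak a(-D)\to\mathfrak a^{\oplus2}\to\mathfrak a(D).$$
Hence $2\psi(i)\le\psi(i-1)+\psi(i+1)$. With $b=\lfloor\sqrt k\rfloor$, this convexity gives
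$$\psi(1)-\psi(0)\ge\frac{\psi(0)-\psi(-b)}b.\tag{9}$$

Put $\zeta=b\,D\cdot M^{n-1}/M^n$. By (2) and the hypothesis on $M^n$, we have $\zeta=O(k^{-1/2})$. In particular $\zeta<1$. We claim that
$$\psi(-b)\le(1-\zeta)^nM^n/n!+Ck^{n-1}.\tag{10}$$

We may assume $\psi(-b)>0$. The base ideal of $H^0(\mathfrak a(kL-bD))$ is contained in $\mathfrak a$. On a common blow-up, the moving part $M'$ of this linear system is nef, and $M-bD-M'$ is effective. Thus
$$0\le M'\cdot M^{n-1}\le(1-\zeta)M^n.$$
The Khovanskii–Teissier inequality $M'^n(M^n)^{n-1}\le(M'\cdot M^{n-1})^n$ holds in every characteristic [La, §1.6]. It gives $M'^n\le(1-\zeta)^nM^n$. Lemma 3.1 and (2) give $\psi(-b)\le M'^n/n!+Ck^{n-1}$, which proves (10).

Since $\zeta^2M^n=O(k^{n-1})$, inequality (10) and the hypothesis on $h(\mathfrak a)=\psi(0)$ give
$$\psi(0)-\psi(-b)\ge b\,\frac{D\cdot M^{n-1}}{(n-1)!}-Ck^{n-1}.$$
Together with (9), this proves (8).

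Take $R$ and $\mathcal E'$ from Lemma 3.3. Summing (8) over the summands of $\mathcal E'(B)$ gives
$$h^0(\mathfrak a\mathcal E'(A))\ge q^nh(\mathfrak a)+\frac{(c_1(\mathcal E')+q^nB)\cdot M^{n-1}}{(n-1)!}-Cq^nk^{n-3/2}.\tag{11}$$

**Step 2: passing from $\mathcal E'$ to $\mathcal E$.** Put $\mathcal T=\mathcal E'/\mathcal E$. We show that, for $q\gg0$,
$$h^0(\mathfrak a\mathcal E'(A))-h^0(\mathfrak a\mathcal E(A))\le\frac{c_1(\mathcal T)\cdot M^{n-1}}{(n-1)!}+Cq^nk^{n-2}.\tag{12}$$

If $n=1$, the left side is at most the length of $\mathcal T$, because $\mathcal E\cap\mathfrak a\mathcal E'=\mathfrak a\mathcal E$. This gives (12).

Let $n\ge2$. The sheaf $\mathcal T$ is a subsheaf of $\mathcal E(R)|_R$, and $R$ is reduced. Let $R_i$ be the components of $R$, and let $r_i$ be the generic rank of $\mathcal T$ on $R_i$. Then $c_1(\mathcal T)=\sum r_iR_i$.

By (6), there are $r_i$ homomorphisms $\mathcal E\to\mathcal O(R)$ such that the induced map
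$$\mathcal T\to\mathcal O_{R_i}(2R)^{\oplus r_i}$$
is injective at the generic point of $R_i$. A section of $\mathfrak a\mathcal E'(A)$ killed by all these maps lies in $\mathcal E(A)$ in codimension one, hence everywhere. It therefore lies in $\mathfrak a\mathcal E(A)$.

The images of sections of $\mathfrak a\mathcal E'(A)$ have entries in $\mathfrak a\mathcal O_{R_i}(A+2R)$. No $R_i$ is contained in the zero set of $\mathfrak a$. So these entries pull back injectively to sections of $M+B+2R$ on the strict transform $\widetilde R_i$.

Put $D'=B+2R+(n-1)H$, a fixed nef class. Apply Lemma 3.1 to each $\widetilde R_i$. The total transform of $R_i$ is $\widetilde R_i$ plus an effective cycle, so the left side of (12) is at most
$$\sum_ir_i\,\frac{(M+D')^{n-1}\cdot\widetilde R_i}{(n-1)!}\le\frac{c_1(\mathcal T)\cdot(M+D')^{n-1}}{(n-1)!}.$$
By (5), the class $c_1(\mathcal T)/q^n$ is a linear combination of the nef classes $H$ and $K+H$, with coefficients bounded in terms of $n$. Expanding and using (2) proves (12).

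Finally, subtract (12) from (11), divide by $q^n$, and let $q\to\infty$ using (5). ∎

## 5. The gain from ordinary products

Fix a weighted basis, and assume condition (i) of Theorem C. Let $h(t)$, $f(t)$ and $M_t$ be the objects of §4 attached to $\mathfrak a_t$. Put
$$y(t)=1-\frac{h(t)}N,\qquad v(t)=\liminf_{q\to\infty}\frac{h^0(\mathfrak a_{q,qt}(qA))}{q^n}.$$
The function $y$ is a nonincreasing, right-continuous step function, and $v$ is nondecreasing. Since $\mathfrak a_t^{[q]}\subset\mathfrak a_{q,qt}$, we have $f\le v\le V$. For $t\ge\rho_N$ we have $y=0$ and $f=v=V$.

For $0<\theta\le1$ define
$$I_\theta=\int_{\{y\le\theta\}}y\,dt,\qquad I=I_1,\qquad \Gamma=\frac k{2V}\int_0^\infty(v-f)\,dt.$$
Since $h(t)\ge\#\{i:\rho_i\le t\}$, we have $I\le\bar\rho$.

**Lemma 5.1.**

*(a) $w_\infty\le\int_0^\infty(V-v)\,dt$.*

*(b) If $0<\theta\le1$ and $t\ge\theta t_1$, then $v(t)\ge\theta^nM_{t_1}^n/n!$.*

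*Proof.* (a) Consider the sheaf of algebras $\bigoplus_{m,t\in\mathbb N}z^t\mathfrak a_{m,t}(mA)$. It is a quotient of $\mathcal O_X[z,T_{ij}]$, via $T_{ij}\mapsto z^{\rho_i}s_i\tau_j$. Since $X$ is proper, its global sections form a finite $\Bbbk[z,T_{ij}]$-module.

In degrees $m\ge m_1$, the quotient of this module by $\bigoplus z^tW_{m,t}$ is $z$-power torsion. It is therefore killed by a single power $z^b$. Thus $H^0(\mathfrak a_{m,t}(mA))\subset W_{m,t+b}$, and
$$w(q)\le b\,h^0(qA)+q\int_0^{\rho_N}c(qA,\mathfrak a_{q,qt})\,dt.$$
Divide by $q^{n+1}$ and apply Fatou's lemma.

(b) Put $j=\lfloor\theta q\rfloor$, and let $\tau$ be a nonzero section of $B$. Multiplication by $s_1^{q-j}\tau^q$ embeds $H^0(\mathfrak a_{t_1}^j(jkL))$ in $H^0(\mathfrak a_{q,qt}(qA))$. For $j\gg0$ the first space is $H^0(jM_{t_1})$. ∎

The next estimate is the main point of the proof. The factor $\theta^{1/n}$ allows $\Gamma$ to absorb the constant $C_0$ of Proposition 4.1 wherever $y$ is small.

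**Proposition 5.2.** *Fix $0<\theta\le1$. For $k$ large,*
$$I_\theta\le64\,\kappa\,\theta^{1/n}\,\Gamma.$$

*Proof.* Put
$$t_0=\min\{t\geq0:y(t)\le\theta\},\qquad\mathfrak b=\mathfrak a_{t_0},\qquad e=2\kappa\theta^{1/n}k.$$

**Step 1: the ideal $\mathfrak b$ has order at most $e$ at every closed point $x$.**

If $2\theta^{1/n}\ge1$, apply (i) to $s_1$. Otherwise put $i=\lfloor2\theta^{1/n}k\rfloor$. For $k$ large, $h^0(iL)>\theta N$, and there is a section $u$ of $(k-i)L$ with $u(x)\ne0$. The subspace $H^0(\mathfrak b(kL))$ has codimension at most $\theta N$, so it meets $u\,H^0(iL)$ nontrivially. By (i), a nonzero element of the intersection has order at most $\kappa i\le e$ at $x$.

**Step 2: a large subbundle of $\mathcal E$.** Put
$$\xi=\frac1{4e},\qquad a=n+1+\lceil\xi k\rceil,\qquad j=\lceil\xi q\rceil,\qquad d=\lceil q^n/2\rceil.$$
The integer $a$ is independent of $k$, and $\xi<1$ for $k$ large. We show that, for $q\gg0$, there is a subbundle
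$$\mathcal G\cong\mathcal O(-aH)^{\oplus d}\subset\mathcal E\qquad\text{with}\qquad\mathcal G\subset F_*(\mathfrak b^j).$$

The sheaf $F_*(\mathfrak b^j)(aH)$ is a quotient of a sum of copies of $F_*\mathcal O(qaH-jkL)$. For $1\le i\le n$ we have $q(a-i)\ell-jk\ge q-k$. By Serre vanishing, $F_*\mathcal O(qaH-jkL)$ is therefore $0$-regular for $q\gg0$. Hence $F_*(\mathfrak b^j)(aH)$ is globally generated.

The fibre of $\mathcal E$ at $x$ is $\mathcal O_x/\mathfrak m_x^{[q]}$. For nonzero $g\in\mathcal O_x$,
$$\operatorname{length}\mathcal O_x/(g,\mathfrak m_x^{[q]})\le\operatorname{ord}_x(g)\,q^{n-1}.$$
To see this, choose regular parameters $y_1,\dots,y_n$ such that $\mathcal O_x/(g,y_2,\dots,y_n)$ has length $\operatorname{ord}_x g$. Then filter $\mathcal O_x/(g,y_2^q,\dots,y_n^q)$ by the monomials in $y_2,\dots,y_n$.

By Step 1, the image of $F_*(\mathfrak b^j)$ in every fibre of $\mathcal E$ therefore has dimension at least
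$$q^n-je\,q^{n-1}\ge\tfrac34q^n-eq^{n-1}\ge d+n$$
for $q\gg0$. Among $d$-tuples of sections of $F_*(\mathfrak b^j)(aH)$, those that become dependent in a given fibre of $\mathcal E(aH)$ have codimension at least $n+1$. A general tuple is thus independent in every fibre, and defines $\mathcal G$.

**Step 3: counting the additional sections.** For $t\ge t_0$ put
$$t'=t_0+\frac{t-t_0}{1-\xi}\ \ge t.$$
Since $(q-j)t'+jt_0\le qt$, we have
$$\mathfrak a_{t'}^{[q]}\,\mathfrak b^j\subset\mathfrak a_{t'}^{\,q-j}\,\mathfrak b^j\subset\mathfrak a_{q,qt}.$$
Hence $F_*\mathfrak a_{q,qt}$ contains both $\mathfrak a_t\mathcal E$ and $\mathfrak a_{t'}\mathcal G$. Their intersection is $\mathfrak a_t\mathcal G$, because $\mathcal G$ is locally a direct summand of $\mathcal E$.

Put $c^-(t)=c(A-aH,\mathfrak a_t)$. Twisting by $A$ and taking sections gives
$$h^0(\mathfrak a_{q,qt}(qA))\ge h^0(\mathfrak a_t\mathcal E(A))+d\,\bigl(c^-(t)-c^-(t')\bigr).$$
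Therefore $v(t)-f(t)\ge\frac12(c^-(t)-c^-(t'))$. Integrating, and using $dt=(1-\xi)\,dt'$, we get
$$\int_{t_0}^\infty(v-f)\,dt\ge\frac\xi2\int_{t_0}^\infty c^-(t)\,dt.$$
By Lemma 3.2 and (1), $c^-(t)\ge Vy(t)/2$ for $k$ large. Hence
$$\Gamma\ge\frac{k\xi}8\,I_\theta=\frac{I_\theta}{64\,\kappa\,\theta^{1/n}}.\qquad∎$$

## 6. Proof of Theorem C

Put
$$\Phi(t)=\frac{v(t)+f(t)}{2V}-\frac{h(t)}N.$$
Then $1-v/V=y-\Phi-(v-f)/(2V)$. Lemma 5.1(a) gives
$$\frac{w_\infty}V\le I-\int_0^\infty\Phi\,dt-\frac\Gamma k.\tag{13}$$
We will show that $-k\int\Phi\le\Gamma/2$.

Since $v\geq f$, Proposition 4.1 gives, for all $t$,
$$k\Phi\ge k\Bigl(\frac fV-\frac hN\Bigr)\ge-C_0\,y.\tag{14}$$
Fix $0<\theta<1/2$ such that
$$64\,\kappa\,C_0\,(\theta^{1/n}+2\theta)\le1/8.\tag{15}$$
Let $t_*=\min\{t\geq0:y(t)\le1/2\}$. Then $t_*\le2I$.

**Claim.** *For $t\ge\theta t_*$,*
$$k\Phi(t)\ge-\min\{\eta,\Lambda y(t)\}-Ck^{-1/2}.\tag{16}$$

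If $v(t)/V-h(t)/N\ge C_0/k$, averaging with the second inequality of (14) gives $\Phi(t)\ge0$, and the claim holds.

Otherwise (1) gives $h(t)\ge v(t)-Ck^{n-1}$. By Lemma 5.1(b) and (7),
$$v(t)\ge M_t^n/n!,\qquad v(t)\ge\theta^nM_{t_*}^n/n!\ge\theta^n(N/2-Ck^{n-1}).$$
Using (7) once more, we obtain
$$h(t)=M_t^n/n!+O(k^{n-1}),\qquad M_t^n\ge\varepsilon k^n,$$
where $\varepsilon>0$ depends only on the family and on $\theta$. So Proposition 4.2 applies.

Put $P=M_t/k$. By Proposition 4.2 and (1),
$$f(t)-\frac VNh(t)\ge\frac{k^{n-1}}{(n-1)!}\bigl(\Theta\cdot P^{n-1}-\mu P^n\bigr)-Ck^{n-3/2}.$$
Dividing by $V$ gives $k\Phi(t)\ge\sigma_L(P)-Ck^{-1/2}$. Also $1-P^n/L^n=y(t)+O(1/k)$. Hypothesis (ii) now proves the claim.

We split $[0,\infty)$ into three parts. On $\{y\le\theta\}$ and on $[0,\theta t_*)$ we use (14). By Proposition 5.2 and (15), these two parts contribute at most
$$C_0I_\theta+2C_0\theta I\le\Gamma/8$$
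to $-k\int\Phi$.

The remaining part has measure at most $I/\theta$, and there we use (16). The set $\{y>\delta\}$ has measure at most $I/\delta$. So the remaining part contributes at most
$$\Lambda I_\delta+\frac\eta\delta I+Ck^{-1/2}I\le64\kappa\Bigl(\Lambda\delta^{1/n}+\frac\eta\delta+Ck^{-1/2}\Bigr)\Gamma\le\frac38\,\Gamma$$
for $k$ large, by Proposition 5.2 and (3). Proposition 5.2 has been used only for the three fixed parameters $\theta$, $\delta$ and $1$.

Thus $-k\int\Phi\le\Gamma/2$. From (13), $I\le64\kappa\Gamma$ and $I\le\bar\rho$, we conclude that
$$\frac{w_\infty}V\le I-\frac\Gamma{2k}\le\Bigl(1-\frac1{128\,\kappa k}\Bigr)\bar\rho.\qquad∎$$

## 7. Proof of Theorem A

The multiplicity of an effective divisor at a point is at most its degree in a projective embedding. So condition (i) holds whenever $\kappa\ge L\cdot H^{n-1}$ for a very ample $H$.

### Part (a)

Here $\Theta\equiv\lambda L/2$. By (2),
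$$\sigma_L(P)=\frac{n\lambda}2\cdot\frac{L\cdot P^{n-1}-P^n}{L^n}\ge0.$$
Apply Theorem C with $\eta=\Lambda=0$.

### Part (b)

We need an intersection inequality. Okounkov bodies are used in a similar way in [JL].

**Lemma 7.1.** *Let $T$ and $L'$ be ample ℚ-divisors on a smooth projective $n$-fold $X$, let $H$ be very ample, and let $P$ be a test class for $L'$. For $1\le\nu\le n$,*
$$n\,T\cdot P^{n-1}\ge\nu\gamma\,P^n,\qquad\text{where}\quad\gamma=\Bigl(\frac{T^\nu\cdot H^{n-\nu}}{L'^{\,\nu}\cdot H^{n-\nu}}\Bigr)^{1/\nu}.$$

*Proof.* We may assume that $P^n>0$ and that the ground field is uncountable. Take a flag cut out by general members of $|H|$, ending at a point over which the model carrying $P$ is isomorphic to $X$. Let $Z$ be its $\nu$-dimensional member.

The associated Okounkov bodies of big ℚ-divisors satisfy
$$n!\operatorname{vol}\Delta(D)=\operatorname{vol}(D),\qquad\Delta(D)+\Delta(D')\subset\Delta(D+D')$$
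in every characteristic [LM]. Write $\mathbb R^n=\mathbb R^{n-\nu}\times\mathbb R^\nu$. We use three inclusions.

1. A translate of $\Delta(P)$ lies in $\Delta(L')$, since $L'-P$ is effective.
2. The projection of $\Delta(L')$ to $\mathbb R^\nu$ lies in $\Delta(L'|_Z)$. Indeed, the last $\nu$ entries of the valuation of a section of $mL'$ are the valuation of a section of $(mL'-bH)|_Z$ for some $b\ge0$. Multiply that section by a section of $bH$ that does not vanish at the flag point.
3. We have $\{0\}\times\Delta(T|_Z)\subset\Delta(T)$, by Serre vanishing.

Let $\Sigma$ be a nonempty slice of $\Delta(P)$ parallel to $\mathbb R^\nu$. The first two inclusions give $\operatorname{vol}\Delta(T|_Z)\ge\gamma^\nu\operatorname{vol}\Sigma$. By the third, for rational $t>0$ the corresponding slice of $\Delta(P+tT)$ contains $\Sigma+t\Delta(T|_Z)$. By Brunn–Minkowski, its volume is at least $(1+t\gamma)^\nu\operatorname{vol}\Sigma$.

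Integrating over the slices gives $(P+tT)^n\ge(1+t\gamma)^\nu P^n$. Differentiate at $t=0$. ∎

To prove (b), we may assume that $S$ is connected and that $\Theta$ is nef on some geometric fibre. The numbers $e_i=\Theta^i\cdot L^{n-i}$ are then constant on $S$ and nonnegative. Let $\nu$ be the largest $i$ with $e_i>0$. Put
$$\varepsilon=\frac1{2j},\qquad T=\Theta+\varepsilon^2L,\qquad L'=\Theta+\varepsilon L,\qquad L_j=L'/\varepsilon=L+j(K+2B).$$
Let $S_j\subset S$ be the open set over which $T$ is ample. It contains every point at which $\Theta$ is nef, and $L_j$ is ample over it. We apply Theorem C to $L_j$ over $S_j$. In the rest of this section, constants are independent of $j$.

Let $\mu'=\Theta\cdot L'^{\,n-1}/L'^{\,n}$. Then
$$n\mu'=\frac{\sum_i i\binom ni e_i\,\varepsilon^{n-i}}{\sum_i\binom ni e_i\,\varepsilon^{n-i}}\in[0,\nu].$$

Let $P$ be a test class for $L'$. Lemma 7.1, with $H$ a fixed very ample multiple of $L$, gives
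$$n\,T\cdot P^{n-1}\ge\nu(1-C\varepsilon)P^n.$$
For $\nu=0$ this is trivial. Since $L'-\varepsilon L/2$ is ample, (2) gives $\varepsilon^2L\cdot P^{n-1}\le2\varepsilon L'^{\,n}$. As $\Theta=T-\varepsilon^2L$ and $n\mu'\le\nu$, it follows that
$$\sigma_{L'}(P)\ge-C\varepsilon.$$

On the other hand, $\mu'\ge0$ and $L'-\Theta$ is nef. So (2) gives
$$\begin{aligned}\sigma_{L'}(P)&=n\mu'\Bigl(1-\frac{P^n}{L'^{\,n}}\Bigr)-n\,\frac{\Theta\cdot(L'^{\,n-1}-P^{n-1})}{L'^{\,n}}\\&\ge-n\,\frac{L'\cdot(L'^{\,n-1}-P^{n-1})}{L'^{\,n}}\ \ge\ -n\Bigl(1-\frac{P^n}{L'^{\,n}}\Bigr).\end{aligned}$$

Now $\sigma_{L_j}(P/\varepsilon)=\varepsilon\,\sigma_{L'}(P)$, and $L_j\cdot H^{n-1}\le C/\varepsilon$. Thus conditions (i) and (ii) hold for $L_j$ with
$$\kappa=C/\varepsilon,\qquad\eta=C\varepsilon^2,\qquad\Lambda=n\varepsilon.$$
Take $\delta=\varepsilon^{1/2}$. The left side of (3) is then $O(\varepsilon^{1/(2n)})$, so (3) holds for all large $j$. This proves Theorem A. ∎

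## 8. Proof of Theorem B

We use coarse moduli schemes in Mumford's sense: the map to the scheme is universal among maps to schemes, and bijective on isomorphism classes of geometric points.

We use Seshadri's theorem [Se] in the following form. Let $\mathrm{SL}_N$ act on a projective scheme over ℤ or over a field, with an ample linearization. Then the stable locus is open and has a quasi-projective categorical quotient whose geometric fibres are the orbits. Every invariant open subset of the stable locus is the preimage of an open subset of the quotient, and that open subset is its categorical quotient.

Cover $\mathcal M$ by a scheme of finite type over which the polarization is represented by a line bundle. If the base is a field, spread this out to a family over a scheme of finite type over ℤ. Choose $j$, $k$ and $m$ by Theorem A(b), with $k$ large enough that
$$L^\sharp=k\bigl(L+j(K+2B)\bigr)$$
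is very ample and has no higher cohomology at every geometric point of $\mathcal M$. Treating the finitely many connected components separately, we may assume that $N=h^0(L^\sharp)$ and the Hilbert polynomial of $L^\sharp+B$ are constant.

Let $U\to\mathcal M$ be the $\mathrm{PGL}_N$-torsor of isomorphisms $\mathbb P(H^0(L^\sharp))\cong\mathbb P^{N-1}$. Its objects have no automorphisms, so $U$ is an algebraic space of finite type, and $\mathcal M=[U/\mathrm{PGL}_N]$. There is an equivariant morphism
$$U\to\mathrm{Hilb}(\mathbb P^{N-1}\times\mathbb P^r).$$
An embedded variety determines $\varphi$ and $kL$. The Picard scheme of a smooth projective family is separated, and the $k$-torsion of each fibre is finite. So this morphism is separated and quasi-finite.

By Zariski's main theorem, $U$ is an open subscheme of a scheme $\overline U$ that is finite over the Hilbert scheme. We can choose $\overline U$ equivariantly. Indeed, relative normalization commutes with smooth base change, so the group acts on the normalization of the Hilbert scheme in $U$. Its structure algebra is a filtered union of finite equivariant subalgebras, and a sufficiently large one defines $\overline U$.

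Pull back the $m$-th Hilbert linearization to $\overline U$, where it is ample. By Theorem A and the Hilbert–Mumford criterion, every geometric point of $U$ is stable. Seshadri's theorem gives a quasi-projective categorical quotient of $U$ whose geometric points are the orbits. Since $\mathrm{SL}_N\to\mathrm{PGL}_N$ is faithfully flat, this quotient is a coarse moduli scheme for $\mathcal M$. ∎
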